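# Weak type does not imply strong type for Fourier multipliers when p > 2

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $2<p<\infty$ we construct a translation-invariant operator that is of weak type $(p,p)$ but is unbounded on $L^p$. This answers a question left open by Zafran (1975) and by Cowling and Fournier (1976). Such operators exist on every infinite locally compact abelian group. On the circle the multiplier can be chosen to take only the values $0$ and $1$, to map $L^2$ into weak $L^p$, and yet to send a continuous function outside $L^p$. We also separate all the intermediate Lorentz classes.

## 1. Introduction

Must a translation-invariant operator of weak type $(p,p)$ be bounded on $L^p$? The following results were known for $1<p<\infty$.

- For $1<p<2$ the answer is no. Zafran [17] proved this on the classical groups, and Cowling and Fournier [9] extended it to infinite locally compact groups.
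- For $p=2$ the answer is yes on amenable groups (Cowling [8]) and no on nonabelian free groups (Szwarc [15]).
- For $p>2$, Cowling and Fournier [9] showed that *restricted* weak type does not imply weak type. They left open whether weak type implies strong type.

Hare and Sato [11] later separated many spaces of Lorentz multipliers, mainly those that improve the second Lorentz index. To my knowledge, the question above has remained open for every $p>2$, even on $\mathbb T$, $\mathbb Z$ and $\mathbb R$. We answer it in the negative.

Write $e(x)=e^{2\pi ix}$. For $\Lambda\subset\mathbb Z$ let $P_\Lambda f=\sum_{k\in\Lambda}\hat f(k)e(kx)$. Recall that the Lorentz spaces $L^{p,s}$ increase with $s$, that $L^{p,p}=L^p$, and that $L^{p,\infty}$ is weak $L^p$.

**Theorem 1.** *Let $2<p<s\le\infty$. There is a set $\Lambda\subset\mathbb N$ such that:*

*(a) $P_\Lambda$ is bounded from $L^2(\mathbb T)$ to $L^{p,s}(\mathbb T)$;*

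*(b) for some continuous $f$, the function $P_\Lambda f$ belongs to no $L^{p,u}(\mathbb T)$ with $p\le u<s$.*

*In particular, $P_\Lambda$ is of weak type $(p,p)$ and is unbounded on $L^p(\mathbb T)$.*

**Theorem 2.** *Let $2<p<s\le\infty$. Let $\mathcal G$ be a locally compact group, with left Haar measure, that contains an infinite abelian subgroup. There is a bounded operator $L^p(\mathcal G)\to L^{p,s}(\mathcal G)$ that commutes with right translations and is not bounded from $L^p(\mathcal G)$ to $L^{p,u}(\mathcal G)$ for any $p\le u<s$.*

Theorem 2 applies to $\mathbb R^d$, $\mathbb T^d$ and $\mathbb Z^d$. On abelian groups the operators in question are Fourier multipliers [2]. Together with the earlier results, this settles the abelian problem:

> On an infinite locally compact abelian group, and for $1<p<\infty$, the multipliers of weak type $(p,p)$ and of strong type $(p,p)$ coincide if and only if $p=2$.

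We do not treat infinite groups all of whose abelian subgroups are finite.

Duality gives a consequence below $2$ as well.

**Corollary 3.** *For $1<q<2$ there is $\Lambda\subset\mathbb N$ such that $\|P_\Lambda 1_A\|_q\le\|P_\Lambda1_A\|_2\le C|A|^{1/q}$ for all measurable $A\subset\mathbb T$, although $P_\Lambda$ is not of weak type $(q,q)$.*

Theorem 1 also gives a "weak $\Lambda(p)$ set" that is not a $\Lambda(p)$ set. Bourgain [6] separated the $\Lambda(p)$ classes for different $p>2$. Lorentz and Orlicz variants of these classes are studied in [10] and [14].

### Method

We use the concentration device of Anderson, Ash, Jones, Rider and Saffari [1]. Let $P$ be a polynomial of degree less than $Q$, and let $D_M(x)=\sum_{j=0}^{M-1}e(jx)$. For large $M$, the $L^p$ mass of
$$P(x)\,D_M(Qx)$$
sits near the points $i/Q$ and is shared among them in proportion to $|P(i/Q)|^p$. In [1] this is used to concentrate the mass of an idempotent (a polynomial with coefficients $0$ or $1$) in a prescribed place. We use it to spread the mass of an idempotent over many widely separated heights. Its weak $L^p$ norm is then much smaller than its $L^p$ norm.

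The difficulty is that the weak $L^p$ bound must hold for *every* polynomial with the same spectrum. Section 3 constructs Riesz products $P$ for which the corresponding statement holds on the grid. This is the main new step. Sections 4 and 5 round the coefficients of $P(x)D_M(Qx)$ at random to $0$ or $1$, as Bonami and Révész [5] did in the concentration problem. Section 6 proves Theorem 2 and does not depend on Sections 4 and 5.

## 2. Conventions and standard facts

Fix $2<p<s\le\infty$ and put $\sigma=s/p\in(1,\infty]$. Constants implied by $\lesssim$ depend only on the exponents. If $d_F(\lambda)$ is the measure of $\{|F|>\lambda\}$, we normalize
$$\|F\|_{p,u}^p=\big\|\lambda^pd_F(\lambda)\big\|_{L^{u/p}((0,\infty),\,p\,d\lambda/\lambda)},\qquad p\le u\le\infty .$$
Then $\|F\|_{p,u}\le\|F\|_{p,p}=\|F\|_p$, and $\|F\|_{p,v}\lesssim\|F\|_{p,u}$ for $u\le v$. Minkowski's inequality in $L^{u/p}$ gives, on a product space,
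$$\|F\|_{p,u}^p\le\int\|F(\cdot,y)\|_{p,u}^p\,dy. \tag{1}$$

Besides the inequalities of Khintchine and Bernstein, we use the following facts.

**(F1)** For $1<\rho<\infty$ and $1\le v\le\infty$, the quasi-norm of $L^{\rho,v}$ is equivalent to a complete norm. A linear operator bounded on $L^\rho$ for all $1<\rho<\infty$ is bounded on $L^{p,u}$. This also holds for Hilbert-valued functions. See [4].

**(F2)** (Marcinkiewicz–Zygmund [18, Ch. X, §7].) Let $F$ have spectrum in $\{0,\dots,N-1\}$, and let $1<\rho<\infty$. Then $\|F\|_{L^\rho(\mathbb T)}$ is comparable, uniformly in $N$, to the $L^\rho$ norm of $j\mapsto F(j/N)$ for the uniform probability on $\mathbb Z/N$.

The same holds for $L^{p,u}$. To see this, apply (F1) to the map from samples to the interpolating polynomial, and to $P_{\{0,\dots,N-1\}}$ followed by sampling.

**(F3)** (Littlewood–Paley [18, Ch. XV].) The map $(F_k)_{k\geq 0}\mapsto\sum_kP_{[2^k,2^{k+1})}F_k$ is bounded from $L^\rho(\mathbb T;\ell^2)$ to $L^\rho(\mathbb T)$ for $1<\rho<\infty$.

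**(F4)** (Uniform convexity [3].) With $p'=p/(p-1)$ and $\theta=p'-1$,
$$\Big\|\frac{y+z}2\Big\|_{p'}^2+\theta\Big\|\frac{y-z}2\Big\|_{p'}^2\le\frac{\|y\|_{p'}^2+\|z\|_{p'}^2}2 .$$

**(F5)** (Open mapping theorem.) If a Banach space $Y$ embeds continuously in a Banach space $Z$, and the two norms are not equivalent on $Y$, then $Y$ is meagre in $Z$.

## 3. Riesz products on finite groups

In this section finite abelian groups $G$ carry counting measure. For a probability measure $\mu$ on the dual group $\widehat G$, define
$$E_\mu f(x)=\sum_{\gamma\in\widehat G}f(\gamma)\gamma(x)\mu(\gamma),\qquad K_\mu=E_\mu1,\qquad W(\mu)=\|E_\mu\|_{L^2(\mu)\to\ell^{p,s}(G)} .$$
The norm $W(\mu)$ refers to scalar $f$. We also apply $E_\mu$ to functions with values in a finite-dimensional Hilbert space $\mathcal H$.

The operator $E_\mu E_\mu^*$ has matrix $K_\mu(x-y)$. Working coordinatewise in $\mathcal H$, we therefore have, for every $A\subset G$,
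$$\sum_{x\in A}\|E_\mu f(x)\|^2\le\big\|(K_\mu(x-y))_{x,y\in A}\big\|_{\rm op}\,\|f\|_{L^2(\mu;\mathcal H)}^2. \tag{2}$$

**Proposition 4.** *Let $q_1,q_2,\dots$ be integers, each at least $2$. There are groups $G_m=\prod_{i\le d_m}\mathbb Z/q_i$ and strictly positive probability measures $\mu_m$ on $\widehat{G_m}$ such that*
$$\sup_mW(\mu_m)<\infty,\qquad\text{while}\qquad \|K_{\mu_m}\|_{p,u}\to\infty\quad\text{for every }p\le u<s.$$

The proof treats first one coordinate, then a block of coordinates, then a product of blocks.

### 3.1. One coordinate

For $q\ge2$ and $0<a\le1/4$, let $\nu_{q,a}$ be the probability measure on the dual of $\mathbb Z/q$ whose kernel is
$$K_{\nu_{q,a}}=1_{\{0\}}+a1_{\{1,-1\}}.$$
The set $\{1,-1\}$ has one element when $q=2$. All masses of $\nu_{q,a}$ lie between $(1-2a)/q$ and $(1+2a)/q$. Put $r_0=(p+2)/2>2$.

**Lemma 5.** *There are $a_0\in(0,1/4]$ and $C_1$, depending only on $p$, with the following property. If $\nu=\nu_{q,a}$ with $a\le a_0$, and $r_0\le r\le p$, then*
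$$\sum_x\|E_\nu f(x)\|^r\le(1+C_1a^r)\,\|f\|_{L^2(\nu;\mathcal H)}^r .$$

*Proof.* By Parseval's identity, every $g$ satisfies
$$\sum_x\|E_\nu g(x)\|^2\le(1+2a)\|g\|^2. \tag{3}$$
Let $\|f\|=1$ and $\phi(x)=\|E_\nu f(x)\|$. Multiplying $f(\gamma)$ by $\gamma(x_0)$ translates $\phi$, so we may assume that $\phi$ is largest at $0$.

Write $f=v+g$, where $v=E_\nu f(0)$ is the mean of $f$, and put $b=\|g\|$. Then $\phi(0)^2=1-b^2$ and $E_\nu f=vK_\nu+E_\nu g$. By (3),
$$\Big(\sum_{x\ne0}\phi(x)^2\Big)^{1/2}\le\sqrt2\,(a+b).$$
Since $2<r\le p$, it follows that
$$\sum_x\phi(x)^r\le1-b^2+C_1(a^r+b^r),\qquad C_1=2^{3p/2}.$$

Define $b_0\in(0,1)$ by $C_1b_0^{r_0-2}=1$. If $b\le b_0$, then $C_1b^r\le b^2$ and we are done. If $b>b_0$, then (3) gives
$$\sum_x\phi(x)^r\le\phi(0)^{r-2}(1+2a)\le(1-b_0^2)^{(r_0-2)/2}(1+2a).$$
This is at most $1$ when $a_0$ is small enough. ∎

For a product measure, regard $f\in L^2(\mu\otimes\nu;\mathcal H)$ as an element of $L^2(\nu;L^2(\mu;\mathcal H))$. Then
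$$E_{\mu\otimes\nu}f(x,y)=E_\mu\big[E_\nu f(y)\big](x). \tag{4}$$
Lemma 5 holds for every $\mathcal H$. Summing first in $x$ and then in $y$ therefore shows that its constants multiply under products.

### 3.2. One block

Fix $0<t\le1$. A *block of length $n$* is a product $H$ of $n$ nontrivial cyclic groups, together with the product $\nu$ of the corresponding measures $\nu_{q,a}$, where
$$a=(t/n)^{1/p}.$$
All estimates below are uniform in the orders of the cyclic groups.

The next lemma says that $\|E_\nu f\|$ has $\ell^p$ mass at most $1+o(1)$ at large heights, mass $O(t)$ at small heights, and almost none in between.

**Lemma 6.** *Let $n$ be large in terms of $p$ and $t$. Let $\|f\|_{L^2(\nu;\mathcal H)}=1$ and $\phi(y)=\|E_\nu f(y)\|$. Split $H$ into*
$$H_1=\{\phi>\sqrt a\},\qquad H_2=\{2a<\phi\le\sqrt a\},\qquad H_3=\{\phi\le2a\}.$$
*Then $|H_1|\le4/a$ and, with $C_2=2^pe^{C_1}$,*
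$$\sum_{H_1}\phi^p\le(1+2\sqrt a)^2,\qquad\sum_{H_2}\phi^p\le4a^{(p-2)/2},\qquad\sum_{H_3}\phi^p\le C_2t .$$

*Proof.* The kernel $K_\nu(y)$ vanishes unless all coordinates of $y$ lie in $\{0,\pm1\}$. In that case it equals $a^k$, where $k$ is the number of nonzero coordinates.

Let $A\subset H$. Join two points of $A$ if they differ by plus or minus a standard basis vector, and let $B$ be the adjacency matrix of this graph. Two distinct points have at most two common neighbours. So the row sums of $B^2$ are at most $3|A|$, and $\|B\|_{\rm op}\le\sqrt{3|A|}$.

The nonnegative matrix $(K_\nu(x-y))_{x,y\in A}$ is entrywise at most $I+aB+a^2J$, where $J$ is the all-ones matrix. By (2),
$$\sum_A\phi^2\le1+a\sqrt{3|A|}+a^2|A|\le\big(1+a\sqrt{|A|}\big)^2. \tag{5}$$

Take $A=H_1\cup H_2$. The left side of (5) is at least $4a^2|A|$. Hence $a\sqrt{|A|}\le1$, and so $\sum_A\phi^2\le4$. This gives $|H_1|\le4/a$ and the bound on $H_2$. Now apply (5) with $A=H_1$. Since $\phi\le1$, we obtain the bound on $H_1$.

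For $H_3$, define $r$ by $na^r=1$. Then $a^{p-r}=t$ and $r\le p$, and $r\to p$ as $n\to\infty$. For large $n$, Lemma 5 and (4) give
$$\sum_H\phi^r\le(1+C_1/n)^n\le e^{C_1}.$$
Therefore $\sum_{H_3}\phi^p\le(2a)^{p-r}e^{C_1}\le C_2t$. ∎

### 3.3. Adding a block

**Lemma 7.** *Fix a finite abelian group $G$, a probability measure $\mu$ on $\widehat G$, and $0<t\le1$. If $(H,\nu)$ is a block of length $n$, then as $n\to\infty$,*
$$W(\mu\otimes\nu)^p\le W(\mu)^p\,\|(1,C_2t)\|_{\ell^\sigma}+o(1).$$

*Proof.* Write $W=W(\mu)$. Let $f$ be a unit vector in $L^2(\mu\otimes\nu)$, and let $F=E_{\mu\otimes\nu}f$. Apply Lemma 6 with $\mathcal H=L^2(\mu)$. By (4), $\|F(\cdot,y)\|_{p,s}\le W\phi(y)$ for each $y\in H$. Put
$$U_i(\lambda)=\lambda^p\,\#\{(x,y)\in G\times H_i:|F(x,y)|>\lambda\},\qquad i=1,2,3.$$
With norms taken in $L^\sigma(p\,d\lambda/\lambda)$, we have $\|F\|_{p,s}^p=\|U_1+U_2+U_3\|_\sigma$. By (1) and Lemma 6,
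$$\|U_1\|_\sigma\le W^p(1+2\sqrt a)^2,\qquad\|U_2\|_\sigma\le4W^pa^{(p-2)/2},\qquad\|U_3\|_\sigma\le W^pC_2t .$$

The function $U_3$ vanishes for $\lambda\ge2a$. On the other hand $U_1(\lambda)\le4|G|a^{-1}\lambda^p$, so
$$\|U_11_{(0,2a)}\|_\sigma\le4|G|a^{-1}(2a)^p=o(1).$$
Thus, up to an error of norm $o(1)$, the function $U_1+U_2+U_3$ is the sum of the two disjointly supported functions $U_11_{[2a,\infty)}$ and $U_3$. The norm of this sum is the $\ell^\sigma$ norm of the pair of their norms. All errors are uniform in $f$, so the lemma follows. ∎

### 3.4. Proof of Proposition 4

With the convention $1/\infty=0$, put
$$t_m=C_2^{-1}\big(m\log^2(m+2)\big)^{-1/\sigma}\in(0,1].$$
Then
$$\prod_m\|(1,C_2t_m)\|_{\ell^\sigma}<\infty,\qquad\sum_mt_m^{u/p}=\infty\quad(p\le u<s). \tag{6}$$

Start with the trivial group $G_0$ and the point mass $\mu_0$. Obtain $(G_m,\mu_m)$ from $(G_{m-1},\mu_{m-1})$ by adding a block with parameter $t_m$, formed from the next $n_m$ groups $\mathbb Z/q_i$. Let $a_m=(t_m/n_m)^{1/p}$. By Lemma 7 we can take $n_m$ so large that
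$$W(\mu_m)^p\le(1+2^{-m})\,\|(1,C_2t_m)\|_{\ell^\sigma}\,W(\mu_{m-1})^p ,$$
and so large that $a_m<a_{m-1}/2$ when $m\ge2$. By (6), $W(\mu_m)$ is bounded.

For $j\le m$, the kernel $K_{\mu_m}$ equals $a_j$ at the $n_j$ basis vectors of the $j$th block. Hence
$$\lambda^pd_{K_{\mu_m}}(\lambda)\ge2^{-p}t_j\qquad\text{for }a_j/2<\lambda<a_j.$$
These intervals are disjoint, so
$$\|K_{\mu_m}\|_{p,u}^u\ge2^{-u}\,p\log2\sum_{j\le m}t_j^{u/p}.$$
By (6) this tends to infinity for $p\le u<s$. ∎

## 4. A selection lemma

The next lemma is a form of the selection estimates of Bourgain [6] and Talagrand [16], and we claim no novelty for it. We include a proof of the exact statement needed. The idea of proving such estimates by greedy descent appears in [19].

In this section $\mathbb Z/N$ carries the uniform probability, $\chi_k(j)=e(kj/N)$, and $\hat g(k)=\langle g,\chi_k\rangle$.

**Lemma 8.** *Fix $\varepsilon>0$, and let $\delta,\tau>0$ satisfy $\delta\tau\le N^{-\varepsilon}$. Form $\Lambda\subset\{0,\dots,N-1\}$ by including the elements independently, each with probability at most $\delta$. With probability tending to $1$ as $N\to\infty$,*
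$$\sum_{k\in\Lambda}|\hat g(k)|^2\le C(p,\varepsilon)\qquad\text{for all }g\in\mathcal B:=\{y:\|y\|_{p'}\le1,\ \|y\|_2^2\le\tau\}.$$

*Proof.* **A smooth potential.** For a function $v$ on $\mathbb Z/N$, put
$$L_v(y)=\operatorname{Re}\langle v,y\rangle-\|y\|_{p'}^2,\qquad\Theta(v)=\max_{y\in\mathcal B}L_v(y),$$
and fix a maximizer $y_v\in\mathcal B$. For $y\in\mathcal B$ we have $L_v((y+y_v)/2)\le\Theta(v)$. By (F4), this implies
$$L_v(y)\le\Theta(v)-\tfrac\theta2\|y-y_v\|_{p'}^2.$$
Add $\operatorname{Re}\langle w,y\rangle$ to both sides, apply Hölder's inequality to $\langle w,y-y_v\rangle$, and maximize over $y$. This gives
$$\Theta(v+w)\le\Theta(v)+\operatorname{Re}\langle w,y_v\rangle+\|w\|_p^2/(2\theta). \tag{7}$$

**The good event.** Let $J=\lceil\log_2N\rceil$. For $\ell\ge0$, let $\mathcal V_\ell$ be the set of sums of $\ell$ functions of the form $\theta2^{-j}\omega\chi_k$, where $1\le j\le J$ and $\omega\in\{\pm1,\pm i\}$. For large $N$ we have $|\mathcal V_\ell|\le N^{2\ell}$. Put
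$$S(v,j)=\{k:|\hat y_v(k)|>2^{-j}\}.$$
By Parseval's identity, $|S(v,j)|\le\tau4^j$. For $m=\lceil e\,4^jN^{-\varepsilon/2}+6(\ell+1)/\varepsilon\rceil$,
$$\mathbb P\big(|\Lambda\cap S(v,j)|\ge m\big)\le(e\,\delta\tau4^j/m)^m\le N^{-\varepsilon m/2}\le N^{-3(\ell+1)}.$$
A union bound shows that, with probability tending to $1$,
$$|\Lambda\cap S(v,j)|\le e\,4^jN^{-\varepsilon/2}+6(\ell+1)/\varepsilon\qquad(1\le j\le J,\ \ell\ge0,\ v\in\mathcal V_\ell). \tag{8}$$
Assume (8) from now on.

**The descent.** Fix $g\in\mathcal B$ and put $\Psi(v)=\Theta(v)-\operatorname{Re}\langle v,g\rangle$. Then $\Psi(0)=0$ and $\Psi\ge-1$. Start at $v=0$ and run stages $j=1,\dots,J$ in turn.

In stage $j$, repeat the following step as long as some $k$ satisfies $|\hat g(k)-\hat y_v(k)|>2\cdot2^{-j}$. Choose $\omega\in\{\pm1,\pm i\}$ with $\operatorname{Re}\langle\omega\chi_k,g-y_v\rangle>2^{-j}$, and replace $v$ by $v+\theta2^{-j}\omega\chi_k$.

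By (7), each such step lowers $\Psi$ by at least $\theta4^{-j}/2$. So stage $j$ ends after a finite number $b_j$ of steps, and $\sum_jb_j4^{-j}\le2/\theta$. The function $v_j$ reached at the end of stage $j$ lies in $\mathcal V_{\ell_j}$, where $\ell_j=b_1+\dots+b_j$. Moreover
$$\sum_j\ell_j4^{-j}\le\frac43\sum_jb_j4^{-j}\le\frac3\theta .$$

By the stopping rule, $|\hat g(k)|>3\cdot2^{-j}$ implies $k\in S(v_j,j)$. Also $|\hat g(k)|\le1$ for all $k$. Splitting according to the size of $|\hat g(k)|$ and using (8), we get
$$\sum_{k\in\Lambda}|\hat g(k)|^2\le9N4^{-J}+36\sum_{j\le J}4^{-j}|\Lambda\cap S(v_j,j)|\le\frac9N+36\Big(eJN^{-\varepsilon/2}+\frac6\varepsilon\Big(\frac3\theta+1\Big)\Big).$$
The right side is bounded in terms of $p$ and $\varepsilon$. ∎

## 5. From the grid to idempotents

For a finite set $\Lambda\subset\mathbb Z$ write $D_\Lambda(x)=\sum_{k\in\Lambda}e(kx)$.

**Proposition 9.** *Let $\mu$ be a probability measure on the dual of $\mathbb Z/Q$, and put $K=K_\mu$ and $W=W(\mu)$. There is a finite nonempty set $\Lambda$ of nonnegative integers such that:*

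*(a) $\|F\|_{L^{p,s}(\mathbb T)}\lesssim(1+W)\|F\|_2$ for every polynomial $F$ with spectrum in $\Lambda$;*

*(b) $\|D_\Lambda\|_{L^{p,u}(\mathbb T)}\gtrsim\|K\|_{\ell^{p,u}}\|D_\Lambda\|_2$ for $p\le u<s$.*

*The implied constants do not depend on $Q$ or $\mu$.*

*Proof.* **The random idempotent.** Identify the dual of $\mathbb Z/Q$ with $\{0,\dots,Q-1\}$. Let $P(x)=\sum_{k<Q}\mu(k)e(kx)$, so that $P(i/Q)=K(i)$. For a large integer $M$, put
$$N=QM,\qquad R=N^{2/p},\qquad L=\lfloor R^{1/3}\rfloor,\qquad\delta=R/M,\qquad\tau=(N/L)^{1-2/p}.$$
Let $\varepsilon=(p-2)/(3p^2)$. As $M\to\infty$ we have $\delta\to0$ and $\delta\tau=QL^{-(1-2/p)}\sim QN^{-2\varepsilon}$. So $\delta<1$ and $\delta\tau\le N^{-\varepsilon}$ for large $M$.

Include each $k\in\{0,\dots,N-1\}$ in $\Lambda$ independently, with probability $\delta\,\mu(k\bmod Q)$. The expected idempotent is the concentrated product of [1]:
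$$\mathbb E\,D_\Lambda(x)=\delta\,P(x)D_M(Qx).$$
At $x=j/N$ this equals $R\widetilde K(j)$, where $\widetilde K(j)=K(j/M)$ if $M$ divides $j$, and $\widetilde K(j)=0$ otherwise.

The difference $D_\Lambda(j/N)-R\widetilde K(j)$ is a sum of independent centred variables of modulus at most $1$, with total variance at most $R$. By Bernstein's inequality, its modulus exceeds $R^{2/3}$ with probability at most $4\exp(-cR^{1/3})$, where $c>0$ is absolute. For large $M$ we may therefore fix a set $\Lambda$ that satisfies both the conclusion of Lemma 8 and
$$\big|R^{-1}D_\Lambda(j/N)-\widetilde K(j)\big|\le R^{-1/3}\qquad\text{for all }j\in\mathbb Z/N. \tag{9}$$

By (F2), it suffices to prove (a) and (b) on $\mathbb Z/N$ with the uniform probability. In the rest of this proof, norms marked $\ell$ use counting measure, and unmarked norms on $\mathbb Z/N$ use the uniform probability. Thus
$$\|F\|_{p,u}=N^{-1/p}\|F\|_{\ell^{p,u}}=R^{-1/2}\|F\|_{\ell^{p,u}}. \tag{10}$$

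**Proof of (b).** The function $K$ takes finitely many values and does not depend on $M$. So for large $M$, (9) gives $|D_\Lambda(i/Q)|\ge R|K(i)|/2$ for all $i$. It also gives $R/2\le|\Lambda|\le2R$. By (10),
$$\|D_\Lambda\|_{p,u}\ge\tfrac12R^{1/2}\|K\|_{\ell^{p,u}}\ge\tfrac13|\Lambda|^{1/2}\|K\|_{\ell^{p,u}}.$$

**Proof of (a): the largest values.** Let $F=\sum_{k\in\Lambda}c_k\chi_k$ with $\sum|c_k|^2=1$. Let $A\subset\mathbb Z/N$ be a set of $L$ points at which $|F|$ is largest.

With $A$ fixed, define $X:\ell^2(\Lambda)\to\ell^2(A)$ by $Xc'=R^{-1/2}\sum_kc'_k\chi_k|_A$. The matrix of $XX^*$ is $R^{-1}D_\Lambda((j-j')/N)$. By (9) and the bound $|A|\le R^{1/3}$, we have, as quadratic forms,
$$XX^*\le\big(\widetilde K(j-j')\big)_{j,j'\in A}+I. \tag{11}$$

For $\mathbf f=(f_b)_{0\le b<M}$ in the Hilbert sum of $M$ copies of $L^2(\mu)$, define a function on $\mathbb Z/N$ by
$$V\mathbf f(b+Mi)=E_\mu f_b(i),\qquad 0\le b<M,\ i\in\mathbb Z/Q.$$
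The matrix of $VV^*$ is $\widetilde K(j-j')$. So the right side of (11) is $YY^*$, where $Y(\mathbf f,h)=V\mathbf f|_A+h$ for $h\in\ell^2(A)$.

Inequality (11) says that $\|X^*z\|\le\|Y^*z\|$ for all $z$. Hence $X=YZ$ for some contraction $Z$. In particular,
$$R^{-1/2}F|_A=V\mathbf f|_A+h\qquad\text{with}\qquad\sum_b\|f_b\|_{L^2(\mu)}^2+\|h\|_{\ell^2}^2\le1 .$$
By (1), and because $p>2$,
$$\|V\mathbf f\|_{\ell^{p,s}}^p\le W^p\sum_b\|f_b\|_{L^2(\mu)}^p\le W^p.$$
Also $\|h\|_{\ell^{p,s}}\le\|h\|_{\ell^2}\le1$. By (10),
$$\|F1_A\|_{p,s}\lesssim1+W. \tag{12}$$

**Proof of (a): the remaining values.** Put $\beta=(L/N)^{1/p}\min_A|F|$. Then $\beta\le\|F1_A\|_{p,\infty}\lesssim1+W$, and $|F|\le\beta(N/L)^{1/p}$ outside $A$.

Let $\rho=\|F1_{A^c}\|_p$. If $\rho\le\beta$, then $\rho\lesssim1+W$. If $\rho>\beta$, consider
$$g=\rho^{1-p}|F|^{p-2}F\,1_{A^c}.$$
It satisfies $\|g\|_{p'}=1$ and $\|g\|_2^2\le\rho^{2-p}\|F1_{A^c}\|_\infty^{p-2}\le\tau$. By Lemma 8,
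$$\rho=\langle F,g\rangle\le\Big(\sum_{k\in\Lambda}|\hat g(k)|^2\Big)^{1/2}\lesssim1 .$$
In both cases $\|F1_{A^c}\|_{p,s}\le\rho\lesssim1+W$. Together with (12), this proves (a). ∎

### Proof of Theorem 1

Apply Proposition 4 with distinct primes $q_i$, so that each $G_m$ is cyclic. Proposition 9 then gives finite sets $\Lambda_m$ with two properties. First, $\|F\|_{p,s}\le C\|F\|_2$ for all polynomials with spectrum in $\Lambda_m$, with $C$ independent of $m$. Second,
$$\|D_{\Lambda_m}\|_{p,u}\big/\|D_{\Lambda_m}\|_2\to\infty\qquad(p\le u<s). \tag{13}$$
Choose $k_1<k_2<\cdots$ with $\max\Lambda_m<2^{k_m}$, and put
$$\Lambda=\bigcup_m\,(2^{k_m}+\Lambda_m).$$

**(a)** Let $F=\sum_mF_m$ be a polynomial in which $F_m$ has spectrum in $2^{k_m}+\Lambda_m$. By (F1), the bound in (F3) extends to $L^{p,s}$. Also $L^{p/2,s/2}$ is normable, because $p>2$. Hence
$$\|F\|_{p,s}^2\lesssim\Big\|\sum_m|F_m|^2\Big\|_{p/2,s/2}\lesssim\sum_m\|F_m\|_{p,s}^2\le C^2\sum_m\|F_m\|_2^2=C^2\|F\|_2^2 .$$
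By density, $L^2_\Lambda:=P_\Lambda L^2(\mathbb T)$ embeds continuously in $L^{p,s}(\mathbb T)$. This proves (a).

**(b)** By (13) and (F5), the space $L^2_\Lambda\cap L^{p,u}$ is meagre in $L^2_\Lambda$ for each $p\le u<s$. Apply Baire's theorem along a sequence $u_i\uparrow s$. We obtain $F_0\in L^2_\Lambda$ that belongs to no $L^{p,u}$ with $p\le u<s$.

It remains to write $F_0=P_\Lambda f$ with $f$ continuous. We use a standard duality argument (see [13]). By (a), $\|F\|_{r_0}\le C'\|F\|_2$ on $L^2_\Lambda$, since $r_0<p$. As $r_0>2$, Hölder's inequality gives
$$\|F\|_2\le C''\|F\|_1\qquad(F\in L^2_\Lambda). \tag{14}$$
The adjoint of $P_\Lambda:C(\mathbb T)\to L^2_\Lambda$ is the inclusion of $L^2_\Lambda$ in the space of measures. By (14) it is bounded below. So $P_\Lambda:C(\mathbb T)\to L^2_\Lambda$ is onto, which proves (b). ∎

### Proof of Corollary 3

Take $\Lambda$ from Theorem 1 with $p=q'$ and $s=\infty$. For a unit vector $F\in L^2_\Lambda$,
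$$\int_A|F|\lesssim|A|^{1/q}\|F\|_{p,\infty}\le C|A|^{1/q}.$$
Taking the supremum over $F$ gives the bound for $\|P_\Lambda1_A\|_2$.

Suppose that $P_\Lambda$ were of weak type $(q,q)$. It would then be bounded from $L^q$ to $L^1$, and hence from $L^q$ to $L^2$ by (14). By duality it would map $L^2$ into $L^p$, contradicting Theorem 1(b). ∎

## 6. Other groups

Let $\Gamma$ be $\mathbb Z$ or a finite abelian group, with counting measure. For a finitely supported function $\psi$ on $\Gamma$, let $N_u(\psi)$ be the norm of $f\mapsto\psi*f$ from $\ell^p(\Gamma)$ to $\ell^{p,u}(\Gamma)$. Call a sequence of such kernels $(\psi_m)$ *separating* if
$$\sup_mN_s(\psi_m)<\infty\qquad\text{and}\qquad N_u(\psi_m)\to\infty\quad(p\le u<s).$$

**Lemma 10.** *There is a separating sequence with $\psi_m$ defined on the group $G_m$ of Proposition 4.*

*Proof.* Write $G=G_m$, $\mu=\mu_m$ and $\hat f(\gamma)=|G|^{-1}\sum_xf(x)\overline{\gamma(x)}$. By Khintchine's inequality there are signs $\epsilon_\gamma=\pm1$ such that
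$$g=\sum_\gamma\epsilon_\gamma\sqrt{\mu(\gamma)}\,\gamma\qquad\text{satisfies}\qquad\|g\|_{\ell^p}\lesssim|G|^{1/p}.$$
Define $\psi_m$ by
$$\psi_m*f=|G|^{1/p}\sum_\gamma\epsilon_\gamma\sqrt{\mu(\gamma)}\,\hat f(\gamma)\,\gamma=|G|^{1/p}E_\mu\big(\epsilon\hat f/\sqrt\mu\big).$$
We have
$$\|\epsilon\hat f/\sqrt\mu\|_{L^2(\mu)}=|G|^{-1/2}\|f\|_{\ell^2}\le|G|^{-1/p}\|f\|_{\ell^p},$$
so $N_s(\psi_m)\le W(\mu)$. On the other hand $\psi_m*g=|G|^{1/p}K_\mu$, so $N_u(\psi_m)\gtrsim\|K_\mu\|_{p,u}$. Proposition 4 finishes the proof. ∎

Part (i) of the next lemma is Calderón's transference argument [7].

**Lemma 11.** *Let $\pi:\Gamma\to\mathcal G$ be a homomorphism into a locally compact group, and let $p\le u\le\infty$. Put $TF(x)=\sum_z\psi(z)F(\pi(-z)x)$. Then $T$ commutes with right translations, and:*

*(i) $\|T\|_{L^p\to L^{p,u}}\le N_u(\psi)$;*

*(ii) if $f\ne0$ is finitely supported and $\pi$ is injective on $S=\operatorname{supp}f\cup\operatorname{supp}(\psi*f)$, then*
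$$\|T\|_{L^p\to L^{p,u}}\ge\|\psi*f\|_{p,u}/\|f\|_p.$$

*Proof.* Left translations commute with right translations, so $T$ does too.

(i) Let $I\subset\Gamma$ be finite and nonempty. Put $I'=I-\operatorname{supp}\psi$ and $F_x(z)=F(\pi(z)x)1_{I'}(z)$. For $z\in I$ we have $TF(\pi(z)x)=\psi*F_x(z)$. As a function on $I\times\mathcal G$, the left side has distribution function $|I|\,d_{TF}$. By (1),
$$|I|\,\|TF\|_{p,u}^p\le\int_{\mathcal G}\|\psi*F_x\|_{p,u}^p\,dx\le N_u(\psi)^p\,|I'|\,\|F\|_p^p .$$
Take $I=\Gamma$ if $\Gamma$ is finite. If $\Gamma=\mathbb Z$, take intervals whose length tends to infinity.

(ii) Choose a compact neighbourhood $U$ of the identity such that the sets $\pi(z)U$, $z\in S$, are disjoint. If $F=\sum_zf(z)1_{\pi(z)U}$, then $TF=\sum_z(\psi*f)(z)1_{\pi(z)U}$. The distribution functions of $F$ and $TF$ are those of $f$ and $\psi*f$, multiplied by the measure of $U$. ∎

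The next step is an extension argument in the spirit of Jodeit [12].

**Lemma 12.** *There is a separating sequence on $\mathbb Z$.*

*Proof.* Apply Lemma 10 with distinct primes $q_i$, so that $\psi_m$ lives on a cyclic group $\mathbb Z/Q$. Define
$$\widetilde\psi_m(z)=(1-|z|/Q)_+\,\psi_m(z\bmod Q),\qquad z\in\mathbb Z.$$
For $0\le b<Q$, partition $\mathbb Z$ into the intervals $b+jQ+[0,Q)$, $j\in\mathbb Z$. Let $T_b$ act on each interval, identified with $\mathbb Z/Q$, as convolution by $\psi_m$. By (1), $\|T_b\|_{\ell^p\to\ell^{p,s}}\le N_s(\psi_m)$.

Two integers $x,y$ lie in the same interval for a proportion $(1-|x-y|/Q)_+$ of the values of $b$. So convolution by $\widetilde\psi_m$ is the average of the operators $T_b$. By (F1), $N_s(\widetilde\psi_m)\lesssim N_s(\psi_m)$.

The periodization of $\widetilde\psi_m$ modulo $Q$ is $\psi_m$. Lemma 11(i), applied to the quotient map $\mathbb Z\to\mathbb Z/Q$, gives $N_u(\widetilde\psi_m)\ge N_u(\psi_m)$. Hence $(\widetilde\psi_m)$ is separating. ∎

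### Proof of Theorem 2

Let $\mathcal M_u$ be the space of bounded operators $L^p(\mathcal G)\to L^{p,u}(\mathcal G)$ that commute with right translations. By (F1) it is a Banach space under an equivalent norm, and it embeds continuously in $\mathcal M_s$ for $u\le s$. We claim that there is a sequence $(T_m)$ in $\mathcal M_p$ that is bounded in $\mathcal M_s$ and unbounded in $\mathcal M_u$, for any given $u\in[p,s)$.

Let $\mathcal A$ be an infinite abelian subgroup of $\mathcal G$.

*Case 1: the elements of $\mathcal A$ have bounded order.* By Prüfer's theorem, $\mathcal A$ is a direct sum of cyclic groups. So there is $q\ge2$ such that $\mathcal A$ contains $(\mathbb Z/q)^d$ for every $d$. Apply Lemma 10 with all $q_i=q$, and embed each $G_m$ in $\mathcal A$. By Lemma 11, the transferred operators $T_m$ have the same norms as the kernels $\psi_m$.

*Case 2: $\mathcal A$ has elements of arbitrarily large or infinite order.* Take $(\psi_m)$ from Lemma 12. Choose finitely supported $f_m\ne0$ with
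$$\|\psi_m*f_m\|_{p,u}\gtrsim N_u(\psi_m)\|f_m\|_p.$$
Choose $x_m\in\mathcal A$ of such large order that $\pi_m(z)=x_m^z$ is injective on $\operatorname{supp}f_m\cup\operatorname{supp}(\psi_m*f_m)$. By Lemma 11, the transferred operators $T_m$ are bounded in $\mathcal M_s$ and unbounded in $\mathcal M_u$.

This proves the claim. By (F5), $\mathcal M_u$ is meagre in $\mathcal M_s$ for each $p\le u<s$. Baire's theorem, applied along a sequence $u_i\uparrow s$, gives an operator in $\mathcal M_s$ that lies in no $\mathcal M_u$ with $p\le u<s$. ∎

## References

1. B. Anderson, J. M. Ash, R. L. Jones, D. G. Rider, B. Saffari, *Exponential sums with coefficients 0 or 1 and concentrated $L^p$ norms*, Ann. Inst. Fourier 57 (2007), 1377–1404.
2. N. Asmar, E. Berkson, T. A. Gillespie, *Note on norm convergence in the space of weak type multipliers*, J. Operator Theory 39 (1998), 139–149.
3. K. Ball, E. A. Carlen, E. H. Lieb, *Sharp uniform convexity and smoothness inequalities for trace norms*, Invent. Math. 115 (1994), 463–482.
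4. C. Bennett, R. Sharpley, *Interpolation of Operators*, Academic Press, 1988.
5. A. Bonami, Sz. Gy. Révész, *Integral concentration of idempotent trigonometric polynomials with gaps*, Amer. J. Math. 131 (2009), 1065–1108.
6. J. Bourgain, *Bounded orthogonal systems and the $\Lambda(p)$-set problem*, Acta Math. 162 (1989), 227–245.
7. A. P. Calderón, *Ergodic theory and translation-invariant operators*, Proc. Nat. Acad. Sci. USA 59 (1968), 349–353.
8. M. Cowling, *Some applications of Grothendieck's theory of topological tensor products in harmonic analysis*, Math. Ann. 232 (1978), 273–285.
9. M. G. Cowling, J. J. F. Fournier, *Inclusions and noninclusion of spaces of convolution operators*, Trans. Amer. Math. Soc. 221 (1976), 59–95.
10. R. J. Grinnell, *Lacunary sets based on Lorentz spaces*, Proc. Amer. Math. Soc. 127 (1999), 3547–3556.
11. K. E. Hare, E. Sato, *Spaces of Lorentz multipliers*, Canad. J. Math. 53 (2001), 565–591.
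12. M. Jodeit, *Restrictions and extensions of Fourier multipliers*, Studia Math. 34 (1970), 215–226.
13. W. Rudin, *Trigonometric series with gaps*, J. Math. Mech. 9 (1960), 203–227.
14. D. Ryou, *A variant of the $\Lambda(p)$ set problem in Orlicz spaces*, arXiv:2110.07135.
15. R. Szwarc, *Convolution operators of weak type (2,2) which are not of strong type (2,2)*, Proc. Amer. Math. Soc. 87 (1983), 695–698.
16. M. Talagrand, *Sections of smooth convex bodies via majorizing measures*, Acta Math. 175 (1995), 273–300.
17. M. Zafran, *Multiplier transformations of weak type*, Ann. of Math. 101 (1975), 34–44.
18. A. Zygmund, *Trigonometric Series*, 2nd ed., Vol. II, Cambridge University Press, 1959.
19. *Bourgain's Lambda(p) selection theorem: a greedy proof with polynomial failure bounds*, preprint, arXiv:2609.12566 (2026).
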